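\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}^3}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Diff}{\mathscr{D}}
\newcommand{\Sh}{\mathscr{S}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Complex surfaces and ideal fluids]{Complex surfaces and shortest paths\\ of an ideal fluid on the 3-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe a non-Fredholm singularity of the $L^2$ exponential map of 3D hydrodynamics at the nonlinear level. We prove that the shortest paths from the identity to the antipodal map in the group of volume-preserving diffeomorphisms of the round $3$-sphere correspond exactly to boundaries of certain complex surfaces in $\C^4$. They depend on a free holomorphic function of two variables and yield explicit time-periodic solutions of the Euler equations. It follows that the exponential map has infinite-dimensional fibres, that a shortest path between smooth configurations need not be smooth, and that its vorticity admits no bound in terms of the endpoints. As examples we obtain infinite-dimensional families of closed geodesics among axisymmetric flows and on every spherical space form of dimension three.
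\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed oriented Riemannian manifold of dimension $n$ with volume form $\mu$. The configurations of an incompressible fluid filling $M$ form the group $\Diff_\mu$ of volume-preserving diffeomorphisms, on which the kinetic energy defines the right-invariant $L^2$ metric. Arnold \cite{Ar} discovered that a curve $\gamma_t$ is a geodesic of this metric precisely when its velocity field $v=\dot\gamma_t\circ\gamma_t^{-1}$ solves the Euler equations
\begin{equation}\label{eq:Euler}
\partial_t v+\nabla_v v=-\nabla p,\qquad \diver v=0.
\end{equation}
On the Sobolev completion $\Diff^s_\mu$ with $s>n/2+1$ the geodesic equation is an ordinary differential equation, by the work of Ebin and Marsden \cite{EM}. There is therefore a smooth exponential map $\exp_e$, which sends an initial velocity to the position of the fluid at time one. Inverting this map amounts to solving the two-point problem of hydrodynamics: find the flows, and in particular the shortest ones, that join two given configurations. We refer to \cite{KMS,DHM} for surveys.

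When $n=2$ the exponential map is Fredholm of index zero, as shown by Ebin, Misio{\l}ek and Preston \cite{EMP}. Its fibres are then locally finite-dimensional, and Lichtenfelz \cite{L} found normal forms near its singularities. Lichtenfelz, Misio{\l}ek and Preston \cite{LMP} extended the Fredholm property to axisymmetric flows with small swirl on $3$-manifolds. Heslin \cite{He} proved that flows on the flat $2$-torus, as well as swirl-free flows on the $3$-torus, are exactly as smooth as their endpoints.

For general 3D flows the Fredholm property fails. The basic example on a closed manifold is the rotation of the round sphere $\Sp\subset\C^2$ generated by the Hopf field $K(x)=ix$. This geodesic reaches its first conjugate point at time $\pi$, at the antipodal map $\iota(x)=-x$, and the order of conjugacy is infinite; see \cite{Mi,EMP,Pr}. However, these results concern only the derivative of $\exp_e$. They leave open whether the infinitely many Jacobi fields come from actual fluid flows, what the set of flows joining $e$ to $\iota$ looks like, and whether a regularity theory for the two-point problem survives in three dimensions.

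In this paper we answer these questions for the shortest flows, and the answer comes from complex analysis. We prove that a unit vector field on $\Sp$ generates a shortest path from $e$ to $\iota$ if and only if its graph bounds a complex surface in $\R^4\times\R^4=\C^4$ (Theorem \ref{thm:class}). No symmetry or smallness is assumed. For fields of class $C^2$ the surface is itself a smooth graph over the $4$-ball, and the space of all such fields deformation retracts onto the Hopf fields (Theorems \ref{thm:ext} and \ref{thm:retract}). The solutions near $K$ are explicit. Their particle trajectories are
\begin{equation}\label{eq:intro}
t\longmapsto e^{it}(a_1,a_2)+e^{-it}\,\overline{f(a)}\,(-\bar a_2,\bar a_1),
\qquad |a|^2\big(1+|f(a)|^2\big)=1,
\end{equation}
where $f$ is an \emph{arbitrary} small holomorphic function of $a\in\C^2$ (Theorem \ref{thm:explicit}). These flows are periodic in time, and they are steady only when $f$ is constant.

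It follows that every smooth Jacobi field which vanishes at $e$ and $\iota$ is tangent to a family of shortest paths, so that $\exp_e$ has an infinite-dimensional fibre. It also follows that the two-dimensional regularity theory has no analogue here, even for minimizers. For every $k$ there is a shortest path from $e$ to $\iota$ of class $C^k$ but not $C^{k+1}$. Moreover, there are diffeomorphisms converging in $C^\infty$ whose unique shortest paths have unbounded vorticity (Theorem \ref{thm:fibre}). All of these examples can be chosen axisymmetric. Our method relies on constant positive curvature, and it does not decide whether $\exp_e$ is surjective.

Formula \eqref{eq:intro} is a three-dimensional relative of Gerstner's waves and of the planar Ptolemaic flows of Abrashkin and Yakubovich \cite{AY}; see also \cite{AC,YZ}. In the steady case, Gluck and Gu \cite{GG} proved that the only volume-preserving great circle flows on $\Sp$ are the Hopf flows. We recover their theorem below, and our retraction is modelled on the one that Gluck and Warner \cite{GW} found for great circle fibrations. Heslin and Preston \cite{HP} recently constructed non-steady solutions on $\Sp$ by a different, spectral method. Large families of minimizers with antipodal endpoints were known for \emph{generalized} flows in the disc, in which particles may split and cross; see Brenier \cite{Br} and Bernot, Figalli and Santambrogio \cite{BFS}. The flows considered here consist of diffeomorphisms.

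Section \ref{sec:back} fixes the notation and recalls the tools we need from complex analysis. The classification is carried out in Section \ref{sec:class} and the explicit solutions are constructed in Section \ref{sec:explicit}. In Section \ref{sec:exp} we apply them to the exponential map. Finally, Section \ref{sec:ex} contains examples, including explicit solutions of the axisymmetric system derived in \cite{LMP} for the Hopf fibration.

\section{Background and the setup}\label{sec:back}

\subsection{Shortest paths}
Let $\B$ be the open unit ball of $\R^4$ and let $\Sp$ be its boundary, with the volume normalized by $\mu(\Sp)=1$. By a \emph{path} we mean a family $\gamma_t$, $0\le t\le T$, of volume-preserving diffeomorphisms of $\Sp$ which is of class $C^1$ in $(t,x)$. It is \emph{shortest} if it minimizes the energy $\int_0^T\|\dot\gamma_t\|^2_{L^2}\,dt$ among all paths with the same endpoints. Equivalently, it has minimal length and constant speed.

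Let $T=\pi$, $\gamma_0=e$ and $\gamma_\pi=\iota$. Each particle joins two antipodal points, so that $\int_0^\pi|\dot\gamma_t(x)|^2dt\ge\pi$. Equality holds only if the particle runs along a great circle at unit speed. The rotation $\gamma_t(x)=e^{it}x$ has energy $\pi$. Hence the shortest paths from $e$ to $\iota$ are exactly the paths of the form
\begin{equation}\label{eq:flow}
\gamma_t(x)=x\cos t+u(x)\sin t,
\end{equation}
where $u=\gamma_{\pi/2}$ is a unit vector field of class $C^1$ tangent to $\Sp$.

We denote by $\Sh$ the set of $C^1$ unit vector fields for which \emph{all the maps \eqref{eq:flow} are volume-preserving diffeomorphisms}. If $u\in\Sh$ then the particles have no covariant acceleration, so the velocity field of \eqref{eq:flow} is a classical solution of \eqref{eq:Euler} with constant pressure. If in addition $u\in H^s$ with $s>5/2$, then $\gamma_t=\exp_e(tu)$. In particular
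\[
\exp_e(\pi u)=\iota,\qquad \exp_e(2\pi u)=e,
\]
and $\gamma_t$ is a closed geodesic.

The obvious elements of $\Sh$ are the \emph{Hopf fields} $u(x)=Ax$, where $A$ is an orthogonal matrix with $A^2=-1$. They form the manifold $O(4)/U(2)$, which is a disjoint union of two $2$-spheres.

\subsection{The geodesic flow as complex multiplication}
We identify $\R^4\times\R^4$ with $\C^4$ by means of $z=x-\sqrt{-1}\,y$. Multiplication by $\sqrt{-1}$ becomes the map
\[
I(x,y)=(y,-x),
\]
and $e^{tI}$ restricts to the geodesic flow on the unit tangent bundle of $\Sp$. This bundle lies in the complex cone
\[
\mathcal Q=\{z_1^2+\dots+z_4^2=0\}=\{(x,y):\ |x|=|y|,\ x\cdot y=0\}.
\]
The description is classical, see Souriau \cite{So}. For a unit vector field $u$ we write
\[
\Lambda_u=\{(x,u(x)):x\in\Sp\}\subset\mathcal Q.
\]

\subsection{Complex analytic sets}
Let $\Lambda\subset\C^4$ be a compact, connected, oriented $C^1$ submanifold of real dimension three. It is called \emph{maximally complex} if each of its tangent spaces contains a complex line. A \emph{complex surface spanning} $\Lambda$ is a bounded analytic subset $V$ of $\C^4\setminus\Lambda$ of pure complex dimension two. The set $\hat V=V\cup\Lambda$ is then compact. We say that $\Lambda$ \emph{bounds} $V$ if, moreover, $V$ has finite volume and its components carry integer multiplicities such that the resulting current has boundary $\Lambda$.

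We will use two standard facts, for which see \cite{Ch}.
\begin{itemize}
\item[(M)] The maximum over $\hat V$ of a convex function on $\C^4$, or of the modulus of a holomorphic polynomial, is attained on $\Lambda$.
\item[(O)] A compact analytic subset of an open set in $\C^N$ is finite. If a point is isolated in its fibre under a holomorphic map from an analytic set of pure dimension $m$ to $\C^m$, then every neighbourhood of that point is mapped onto a neighbourhood of its image.
\end{itemize}
We also need three theorems.

\begin{theorem}[Harvey and Lawson \cite{HL}]\label{thm:HL}
The manifold $\Lambda$ bounds a complex surface if and only if it is maximally complex.
\end{theorem}

\begin{theorem}[Bochner; see \cite{HL}]\label{thm:Boch}
Let $\Omega\subset\C^2$ be a bounded domain with connected boundary of class $C^k$, where $1\le k\le\infty$. Suppose that $f\in C^k(\partial\Omega)$ is a CR function, that is, $df$ is complex linear on the complex line in each tangent space of $\partial\Omega$. Then $f$ extends to a function in $C^k(\bar\Omega)$ which is holomorphic in $\Omega$.
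\end{theorem}

\begin{theorem}[Sampaio \cite{Sa}]\label{thm:Sam}
If a point of a complex analytic set in $\C^N$ has a neighbourhood which, with the distance induced from $\C^N$, is bi-Lipschitz homeomorphic to a Euclidean ball, then it is a smooth point.
\end{theorem}

\section{Shortest paths to the antipodal map}\label{sec:class}

Let $u$ be a unit vector field of class $C^1$ on $\Sp$. We regard it as a map into $\R^4$, so that its differential is
\begin{equation}\label{eq:du}
du(X)=\nabla_Xu-\langle X,u\rangle\,x .
\end{equation}
Let $u^\perp\subset T_x\Sp$ be the plane orthogonal to $u(x)$. Since $|u|=1$, the differential $du$ maps this plane to itself. We denote the restriction by $B\colon u^\perp\to u^\perp$.

\begin{theorem}\label{thm:class}
The following conditions on a $C^1$ unit vector field $u$ are equivalent.
\begin{enumerate}
\item[(a)] $u$ generates a shortest path from $e$ to $\iota$, that is, $u\in\Sh$.
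\item[(b)] $B^2=-1$ at every point of $\Sp$.
\item[(c)] The graph $\Lambda_u$ bounds a complex surface in $\C^4$.
\end{enumerate}
The surface in \textup{(c)} necessarily lies in the cone $\mathcal Q$.
\end{theorem}

\begin{proof}
Let $\gamma_t$ be given by \eqref{eq:flow}. The vectors $\gamma_t(x)$ and $\dot\gamma_t(x)$ are obtained from $x$ and $u(x)$ by a rotation of the plane which they span. Hence the tangent space at $\gamma_t(x)$ is the orthogonal sum of $\R\dot\gamma_t(x)$ and the fixed plane $u^\perp$. From \eqref{eq:du} we get
\[
d\gamma_t(u)=\dot\gamma_t+\sin t\,\nabla_uu,\qquad d\gamma_t(X)=(\cos t+B\sin t)X\quad\text{for } X\in u^\perp .
\]
Since $\nabla_uu\in u^\perp$, the Jacobian of $\gamma_t$ equals
\[
\det(\cos t+B\sin t)=\cos^2t+\tr B\,\sin t\cos t+\det B\,\sin^2t .
\]
This is identically one if and only if $\tr B=0$ and $\det B=1$, which for a real $2\times2$ matrix means $B^2=-1$. A $C^1$ map of $\Sp$ with Jacobian one is a covering, and therefore a diffeomorphism. Thus (a) and (b) are equivalent.

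The tangent space of $\Lambda_u$ consists of the vectors $(X,du(X))$ with $X\in T_x\Sp$. If $B^2=-1$ then the plane $\{(X,BX):X\in u^\perp\}$ is invariant under $I$, so it is a complex line. Conversely, suppose that $X\ne0$ and that $I(X,du(X))=(du(X),-X)$ is also tangent to $\Lambda_u$. Then $du(X)$ is tangent to $\Sp$, so $X\in u^\perp$ by \eqref{eq:du}, and $B^2X=-X$. The vectors $X$ and $BX$ are then independent, which gives $B^2=-1$. Hence (b) says precisely that $\Lambda_u$ is maximally complex, and it is equivalent to (c) by Theorem \ref{thm:HL}.

The last assertion follows from (M) applied to the polynomial defining $\mathcal Q$.
\end{proof}

\subsection{Extension to the ball}
In general the surfaces produced by Theorem \ref{thm:HL} may have singularities and topology. We show next that ours have neither. The proof uses translations, in the manner of the classical Lipschitz estimate for minimizers under the bounded slope condition.

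\begin{lem}\label{lem:slide}
Let $V$ and $V'$ be complex surfaces spanning $\Lambda$ and $\Lambda'$. Let $\mathcal O\subset\C^4$ be a connected unbounded set which meets neither $\Lambda-\hat V'$ nor $\hat V-\Lambda'$. Then $\mathcal O$ does not meet $\hat V-\hat V'$.
\end{lem}

\begin{proof}
The set $E=\mathcal O\cap(\hat V-\hat V')$ is bounded and relatively closed in $\mathcal O$. Let $w\in E$. The pairs $(z,z')\in\hat V\times\hat V'$ with $z-z'=w$ form a compact set, which by assumption lies in $V\times V'$. It is a fibre of the holomorphic map
\[
V\times V'\to\C^4,\qquad (z,z')\mapsto z-z',
\]
whose source has pure dimension four. By (O) this fibre is finite and the image of the map contains a neighbourhood of $w$. Thus $E$ is also relatively open in $\mathcal O$. Since $\mathcal O$ is connected and unbounded, $E$ is empty.
\end{proof}

\begin{theorem}\label{thm:ext}
Let $u\in\Sh$ be of class $C^2$. Then $u$ extends to a Lipschitz map $U\colon\bar\B\to\R^4$ which is real analytic in $\B$ and satisfies
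\begin{equation}\label{eq:U}
(dU)^2=-1,\qquad |U(x)|=|x|,\qquad U(x)\cdot x=0 .
\end{equation}
The graph of $U$ over $\B$ is a smooth complex surface, and it contains every complex surface spanning $\Lambda_u$. If $U'$ is the extension of another such field $u'$, then
\begin{equation}\label{eq:compare}
\max_{\bar\B}|U-U'|=\max_{\Sp}|u-u'| .
\end{equation}
\end{theorem}

\begin{proof}
Let $V$ be any complex surface spanning $\Lambda_u$. By (M) we have $|x|\le1$ on $\hat V$.

We begin with an estimate at the boundary. Extend $u$ arbitrarily to a compactly supported $C^2$ map of $\R^4$. There is a constant $C>0$ such that for every $x_0\in\Sp$ the differential $A$ of the extension at $x_0$ has norm at most $C$ and
\[
|u(x)-u(x_0)-A(x-x_0)|\le C|x-x_0|^2=2C\,x_0\cdot(x_0-x),\qquad x\in\Sp .
\]
In other words, the convex function
\[
(x,y)\mapsto|y-u(x_0)-A(x-x_0)|-2C\,x_0\cdot(x_0-x)
\]
is nonpositive on $\Lambda_u$. By (M) it is nonpositive on $\hat V$. Setting $L=3C$ we obtain
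\begin{equation}\label{eq:bdry}
|y-u(x_0)|\le L|x-x_0|\qquad\text{for all } (x,y)\in\hat V,\ x_0\in\Sp .
\end{equation}

Now let $V$ and $V'$ be two surfaces spanning $\Lambda_u$, possibly equal. The set
\[
\mathcal O=\{(x,y):|y|>L|x|\}
\]
is connected and unbounded, and by \eqref{eq:bdry} it satisfies the hypothesis of Lemma \ref{lem:slide}. Therefore
\begin{equation}\label{eq:lip}
|y-y'|\le L|x-x'|\qquad\text{for all } (x,y)\in\hat V,\ (x',y')\in\hat V' .
\end{equation}

Take for $V$ the surface bounded by $\Lambda_u$, which exists by Theorem \ref{thm:class}. By \eqref{eq:lip} with $V'=V$, the set $\hat V$ is the graph of a Lipschitz map $U$ defined on a compact subset of $\bar\B$. Project the current carried by $V$ to the first factor $\R^4$. The result is a compactly supported $4$-current with boundary $\pm\Sp$, so by the constancy theorem it equals $\pm\B$. Hence $U$ is defined on all of $\bar\B$, and $V$ is its graph over $\B$. Using \eqref{eq:lip} once more we see that every other spanning surface $V'$ is contained in $V$.

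Being a Lipschitz graph, $V$ is smooth by Theorem \ref{thm:Sam}. By \eqref{eq:lip} its tangent spaces contain no nonzero vector of the form $(0,y)$. The projection $V\to\B$ is thus a real analytic diffeomorphism, and $U$ is real analytic in $\B$. The tangent space $\{(X,dU(X))\}$ is invariant under $I$, which gives $(dU)^2=-1$. The other two identities in \eqref{eq:U} say that $V\subset\mathcal Q$.

Finally, let $m=\max|u-u'|$ and apply Lemma \ref{lem:slide} to the graphs of $U$ and $U'$ with $\mathcal O=\{(0,y):|y|>m\}$. The hypothesis holds because the only points of these graphs lying over $\Sp$ are those of $\Lambda_u$ and $\Lambda_{u'}$. The conclusion is \eqref{eq:compare}.
\end{proof}

\subsection{The space of shortest paths}
Restricting $U$ to smaller spheres produces new shortest paths, and so determines the topology of the set of all of them.

\begin{theorem}\label{thm:retract}
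The space $\Sh\cap C^2$, with the uniform topology, deformation retracts onto the Hopf fields by means of the homotopy
\[
u^{r}(x)=r^{-1}U(rx)\quad(0<r\le1),\qquad u^0(x)=dU(0)x .
\]
In particular, it has the homotopy type of a disjoint union of two $2$-spheres, and its real analytic elements are dense.
\end{theorem}

\begin{proof}
Let $0<r<1$. By \eqref{eq:U}, $u^r$ is a real analytic unit vector field. Its operator $B$ is a restriction of $dU(rx)$, so $B^2=-1$ and $u^r\in\Sh$ by Theorem \ref{thm:class}. Expanding \eqref{eq:U} at the origin shows that $dU(0)$ is orthogonal with square $-1$, so $u^0$ is a Hopf field. The extension of a Hopf field is linear, hence Hopf fields are fixed by the homotopy. The map $(u,r)\mapsto u^r$ is continuous for $r>0$ by \eqref{eq:compare}.

To prove continuity at $r=0$, it suffices by \eqref{eq:compare} to show that if $U_n\to U$ uniformly then $dU_n\to dU$ uniformly near the origin. Let $V_n$ and $V$ be the graphs, and let $P$ be a complex linear projection of $\C^4$ onto $T_0V$. Choose a small closed ball $\beta$ about $0\in\R^4$ on which $x\mapsto P(x,U(x))$ is an embedding. Choose also a ball $\beta'$ about $0\in T_0V$ whose closure lies in the interior of the image.

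For large $n$ the map $x\mapsto P(x,U_n(x))$ on $\beta$ has degree $\pm1$ over $\beta'$. Hence $P$ maps the part of $V_n$ lying over $\beta$ and over $\beta'$ properly and holomorphically onto $\beta'$, with a single sheet. That part of $V_n$ is therefore the graph of a holomorphic map $\beta'\to\ker P$. These maps converge uniformly to the one describing $V$, so they converge in $C^1$ near the origin. The same then holds for $U_n$.
\end{proof}

As a byproduct we obtain a new proof of the theorem of Gluck and Gu.

\begin{cor}[\cite{GG}]
If $u\in\Sh\cap C^2$ generates a steady flow, then it is a Hopf field.
\end{cor}

\begin{proof}
The graph of the velocity field at time $t$ is $e^{tI}\Lambda_u$. If the flow is steady then $e^{tI}V$ spans $\Lambda_u$, so $V$ is invariant under $e^{tI}$ by Theorem \ref{thm:ext}. Near the origin $V$ is the graph of a holomorphic map defined on $T_0V$ which commutes with multiplication by unit complex numbers. Such a map is linear. Hence $U$ is linear near the origin, and therefore everywhere.
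\end{proof}

\section{Explicit solutions}\label{sec:explicit}

We now write $\R^4=\C^2$ and put
\[
Ja=(-\bar a_2,\bar a_1).
\]
The map $J$ is an antilinear isometry with $J^2=-1$, and $Ja$ is Hermitian orthogonal to $a$. Introduce coordinates $(a,c)\in\C^2\times\C^2$ on $\R^4\times\R^4$ by
\begin{equation}\label{eq:ac}
x=a+Jc,\qquad y=i(a-Jc).
\end{equation}
In these coordinates $I(a,c)=(ia,ic)$. Furthermore $|x|^2-|y|^2$ and $x\cdot y$ are, up to nonzero constant factors, the real and imaginary parts of $a_1c_2-a_2c_1$. Thus $\mathcal Q=\{a_1c_2=a_2c_1\}$.

The Hopf field $K(x)=ix$ corresponds to the plane $c=0$, and nearby surfaces in $\mathcal Q$ are given by $c=f(a)a$. This leads to the maps
\begin{equation}\label{eq:Phi}
\Phi_t(a)=e^{it}a+J\big(e^{it}f(a)a\big)=e^{it}a+e^{-it}\,\overline{f(a)}\,Ja .
\end{equation}
We will use the derivatives of $f$ along $a$ and along $Ja$, namely
\[
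Nf=a_1\partial_1f+a_2\partial_2f,\qquad Hf=-\bar a_2\,\partial_1f+\bar a_1\,\partial_2f .
\]

\begin{theorem}\label{thm:explicit}
Let $f\in C^k(\bar\B)$, $1\le k\le\infty$, be holomorphic in $\B$ and suppose that
\begin{equation}\label{eq:cond}
|Hf|<1+|f|^2+\re(\bar f\,Nf)\qquad\text{on }\bar\B .
\end{equation}
Then
\[
\Sigma_f=\{a\in\bar\B:\ |a|^2(1+|f(a)|^2)=1\}
\]
is a $C^k$ sphere, each $\Phi_t\colon\Sigma_f\to\Sp$ is a diffeomorphism, and $\gamma_t=\Phi_t\circ\Phi_0^{-1}$ is a shortest path from $e$ to $\iota$ for $0\le t\le\pi$. Its initial velocity $u_f\in\Sh$ is of class $C^k$ and is given by
\begin{equation}\label{eq:uf}
u_f(x)=ix-2i\,\overline{f(a)}\,Ja,\qquad x=\Phi_0(a).
\end{equation}
The map $f\mapsto u_f$ is injective, and the flow is steady if and only if $f$ is constant.
\end{theorem}

Observe that \eqref{eq:cond} holds for every $f$ which is small in $C^1(\bar\B)$.

\begin{proof}
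Extend $f$ to a $C^k$ function on a neighbourhood of $\bar\B$ and let $\rho=|a|^2(1+|f|^2)$. On $\bar\B\setminus\{0\}$ we have
\[
r\,\partial_r\rho=2|a|^2\big(1+|f|^2+\re(\bar f\,Nf)\big)>0,
\]
while $\rho(0)=0$ and $\rho\ge1$ on the unit sphere. So $\Sigma_f$ is a radial graph of class $C^k$. Since $Ja$ is Hermitian orthogonal to $a$,
\begin{equation}\label{eq:rho}
|\Phi_t|^2=\rho .
\end{equation}
The differential of $f$ is complex linear on $\bar\B$, so \eqref{eq:Phi} gives
\begin{equation}\label{eq:rot}
d\Phi_t(\xi)=d\Phi_0(e^{it}\xi),\qquad \xi\in\C^2 .
\end{equation}
Hence the Jacobian $\Delta$ of $\Phi_t$, as a map of $\R^4$, does not depend on $t$.

To compute $\Delta$ at $a\neq0$, write $\xi=\alpha a+\beta Ja$ and $d\Phi_0(\xi)=\alpha'a+\beta'Ja$. Since $J\xi=\bar\alpha Ja-\bar\beta a$ and $df(\xi)=\alpha Nf+\beta Hf$, we find
\begin{equation}\label{eq:dPhi}
\alpha'=\alpha-\bar f\bar\beta,\qquad \beta'=\beta+(\bar f+\overline{Nf})\,\bar\alpha+\overline{Hf}\,\bar\beta .
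\end{equation}
The substitution $(\alpha,\beta)\mapsto(\alpha',\beta)$ has determinant one, and in the new variables
\[
\beta'=(1+|f|^2+f\,\overline{Nf})\,\beta+\overline{Hf}\,\bar\beta+(\bar f+\overline{Nf})\,\overline{\alpha'} .
\]
Therefore
\[
\Delta=\big|1+|f|^2+\bar f\,Nf\big|^2-|Hf|^2,
\]
which is positive by \eqref{eq:cond}.

Up to a constant factor, $\mu$ is the quotient of the Euclidean volume form by $d|x|^2$. By \eqref{eq:rho}, the form $\Phi_t^*\mu$ on $\Sigma_f$ is the same multiple of the quotient of $\Delta$ times the Euclidean volume form by $d\rho$. It vanishes nowhere and is independent of $t$. Consequently $\Phi_t\colon\Sigma_f\to\Sp$ is a covering, hence a diffeomorphism, and $\gamma_t$ preserves $\mu$.

By \eqref{eq:Phi} we have $\Phi_t=\Phi_0\cos t+\Phi_{\pi/2}\sin t$. Thus $\gamma_t$ has the form \eqref{eq:flow} with $u=\Phi_{\pi/2}\circ\Phi_0^{-1}$, which is \eqref{eq:uf}.

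The graph of $u_f$ is $\{(a,f(a)a):a\in\Sigma_f\}$ in the coordinates \eqref{eq:ac}. It determines $\Sigma_f$ and the values of $f$ there, so it determines $f$ by the maximum principle and analytic continuation. In the same way, it is invariant under $e^{tI}$ if and only if $f(e^{it}a)=f(a)$ for all $a$ and $t$, that is, if and only if $f$ is constant.
\end{proof}

Provided that the domain of $f$ is allowed to vary, formula \eqref{eq:uf} gives all solutions near $K$.

\begin{prop}\label{prop:local}
Let $u\in\Sh$ be sufficiently close to $K$ in the $C^1$ norm. Then there are a bounded domain $\Omega\subset\C^2$ with $C^1$ boundary and a function $f\in C^1(\bar\Omega)$, holomorphic in $\Omega$, such that $u$ is given by \eqref{eq:uf} with $a\in\partial\Omega$.
\end{prop}

\begin{proof}
On $\Lambda_u$ the coordinate $a=(x-iu(x))/2$ is $C^1$ close to the inclusion of $\Sp$ in $\C^2$. It therefore embeds $\Lambda_u$ as the boundary of a domain $\Omega$. Since $\Lambda_u\subset\mathcal Q$ and $a\ne0$, we have $c=f(a)a$ on $\Lambda_u$ for some $f\in C^1(\partial\Omega)$. By the proof of Theorem \ref{thm:class} each tangent space of $\Lambda_u$ contains a complex line. This line projects onto the complex tangent line of $\partial\Omega$, on which $dc$, and hence $df$, is complex linear. Now apply Theorem \ref{thm:Boch}.
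\end{proof}

\section{The exponential map at the first conjugate point}\label{sec:exp}

Throughout this section $s>5/2$. We first identify the Jacobi fields responsible for the conjugate point $\iota=\exp_e(\pi K)$. It is known that they form an infinite-dimensional space \cite{Pr}, but we need their precise form. Let $\bar H$ be the complex conjugate of the operator $H$. It is tangent to $\Sp$, and the CR functions on $\Sp$ are the solutions of $\bar Hg=0$.

\begin{prop}\label{prop:kernel}
If a smooth divergence-free field $w$ lies in the kernel of $d\exp_e(\pi K)$, then $w(x)=\overline{g(x)}\,Jx$ for some smooth CR function $g$ on $\Sp$.
\end{prop}

\begin{proof}
Let $Y$ be the Jacobi field along $\gamma_t=e^{it}$ with $Y(0)=0$ and $Y'(0)=w$, so that $Y(\pi)=0$. Here the prime is the covariant derivative along particle paths. The pressure of $\gamma_t$ is constant, so linearizing the Lagrangian equations gives
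\[
Y''+Y^\perp=-\nabla q\circ\gamma_t,\qquad \diver(Y\circ\gamma_t^{-1})=0,
\]
where $q$ is a function and $Y^\perp$ is the component of $Y$ orthogonal to $\dot\gamma_t$. Take the inner product with $Y$ and integrate. The gradient term drops out and we get
\[
\int_{\Sp}\int_0^\pi\big(|Y'|^2-|Y^\perp|^2\big)\,dt\,d\mu=0 .
\]
By Wirtinger's inequality the inner integral is nonnegative. It vanishes only if $Y$ is the product of $\sin t$ with a parallel field orthogonal to $\dot\gamma_t$. Such a parallel field is a constant vector in $\C\,Jx$. Hence $Y(t,x)=\sin t\;\overline{g(x)}\,Jx$ for some smooth function $g$.

The fields $x\mapsto Jx$ and $x\mapsto iJx$ are Killing, and they act on functions as $H+\bar H$ and $iH-i\bar H$. It follows that $\diver(\bar h\,Jx)=2\re\bar Hh$ for every function $h$. The field $Y\circ\gamma_t^{-1}$ is of this form with $h(x)=\sin t\;e^{-it}g(e^{-it}x)$. Its divergence at the point $e^{it}x$ is therefore
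\[
2\sin t\,\re\big(e^{it}\,\bar Hg(x)\big).
\]
Since this vanishes for all $t$, we conclude that $\bar Hg=0$.
\end{proof}

We can now state the main consequences for the two-point problem.

\begin{theorem}\label{thm:fibre}
Let $M$ be the round $3$-sphere.
\begin{enumerate}
\item[(i)] Every smooth vector in the kernel of $d\exp_e(\pi K)$ is tangent to a smooth curve in the fibre $\exp_e^{-1}(\iota)$. This fibre contains smooth submanifolds through $\pi K$ of arbitrarily large dimension, consisting of real analytic fields which generate shortest paths.
\item[(ii)] For every integer $k\ge1$ there is a shortest path from $e$ to $\iota$ whose initial velocity is of class $C^k$ but not $C^{k+1}$. In particular, for every $s$ there is a minimizing geodesic in $\Diff^s_\mu$ which has real analytic endpoints and is not smooth.
\item[(iii)] There are real analytic fields $u_n\in\Sh$ such that
\[
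\|u_n-K\|_{L^\infty}\le\frac1{2\sqrt n},\qquad \|\curl u_n\|_{L^\infty}\ge\frac{\sqrt n}2 .
\]
\item[(iv)] There are real analytic diffeomorphisms $\eta_n\in\Diff_\mu$ converging to $\iota$ in $C^\infty$, each of which is joined to $e$ by a unique shortest path on $[0,1]$. These paths are real analytic, and their initial vorticities tend to infinity in $L^\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $w=\bar g\,Jx$ be as in Proposition \ref{prop:kernel}. By Theorem \ref{thm:Boch}, $g$ extends to a holomorphic function in $\B$ which is smooth up to the boundary. For small real $\varepsilon$ the function $f=\varepsilon g/2i$ satisfies \eqref{eq:cond}. By the implicit function theorem $u_f(x)$ is smooth in $(\varepsilon,x)$, and \eqref{eq:uf} gives
\[
u_f=K+\varepsilon w+O(\varepsilon^2).
\]
Since $\exp_e(\pi u_f)=\iota$, this proves the first assertion. Similarly, the map $f\mapsto u_f$ is smooth near zero on the space of polynomials of any given degree. Its differential at zero is injective, which proves the second assertion.

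For the remaining parts we take $f$ to be a function of
\[
\zeta=2a_1a_2 .
\]
On $\bar\B$ we have $|\zeta|\le|a|^2\le1$ and
\begin{equation}\label{eq:zeta}
N\zeta=2\zeta,\qquad H\zeta=2(|a_1|^2-|a_2|^2),\qquad |H\zeta|^2=4(|a|^4-|\zeta|^2)\le4(1-|\zeta|^2).
\end{equation}
Let $b=(1,1)/\sqrt2$, so that $\zeta(b)=1$.

(ii) Let $f=\varepsilon(1-\zeta)^{k+1/2}$. This function is holomorphic in $\B$ and of class $C^k$ on $\bar\B$, and it satisfies \eqref{eq:cond} when $\varepsilon>0$ is small. Hence $u_f\in\Sh\cap C^k$.

Suppose that $u_f$ is of class $C^{k+1}$. Then the coordinates $a$ and $c=f(a)a$ of the point $(x,u_f(x))$ are $C^{k+1}$ functions of $x\in\Sp$, and so is $f(a(x))$. Since $f(b)=0$, the point $b$ lies on $\Sigma_f$ and the vector $ib$ is tangent to $\Sigma_f$ there. Choose a smooth curve $x(\tau)$ in $\Sp$ for which $a(x(\tau))=b+i\tau b+o(\tau)$. Along it $1-\zeta=-2i\tau+o(\tau)$, and so
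\[
|f(a(x(\tau)))|=\varepsilon\,|2\tau|^{k+1/2}(1+o(1)).
\]
By Taylor's theorem this is impossible for a function of class $C^{k+1}$. For the last assertion of (ii) take $k\ge s$.

(iii) Let $f=\zeta^n/(4\sqrt n)$. Then $\bar f\,Nf=2n|f|^2\ge0$. Using \eqref{eq:zeta} and the inequality $n\,r^{n-1}(1-r)\le1$ for $0\le r\le1$, we find
\[
|Hf|\le\tfrac12\sqrt n\,|\zeta|^{n-1}\sqrt{1-|\zeta|^2}\le\tfrac12 .
\]
Thus \eqref{eq:cond} holds. Put $u=u_n=u_f$. The first estimate follows at once from \eqref{eq:uf}.

Since $|u|=1$ we have $\nabla_uu=\curl u\times u$, and so $|\curl u|\ge|\nabla_uu|$. We evaluate $\nabla_uu$ at $x=\Phi_0(a)$, where $a$ is the point of $\Sigma_f$ which is a positive multiple of $b$. At this point $f>0$, $Hf=0$ and $Nf=2nf$.

Let $\xi=\alpha a+\beta Ja$ be the vector with $d\Phi_0(\xi)=u(x)=ia-if\,Ja$. By \eqref{eq:dPhi},
\[
\alpha-f\bar\beta=i,\qquad \beta+(2n+1)f\bar\alpha=-if,
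\qquad\text{whence}\qquad
\beta=\frac{2nif}{1+(2n+1)f^2}.
\]
Since $u\circ\Phi_0=\Phi_{\pi/2}$, formula \eqref{eq:rot} gives $du(u)=d\Phi_0(i\xi)$. Using \eqref{eq:dPhi} again together with the two equations above, we obtain
\[
du(u)=(-1+2if\bar\beta)\,a+(2i\beta-f)\,Ja=-x+2i(f\bar\beta\,a+\beta\,Ja).
\]
By \eqref{eq:du} the last term is $\nabla_uu$. As $|a|^2(1+f^2)=1$, its length is
\[
|\nabla_uu|=2|\beta|=\frac{4nf}{1+(2n+1)f^2}.
\]
At our point $f^2\le1/(16n)$ and $\zeta=|a|^2=(1+f^2)^{-1}$, so $\zeta^n\ge e^{-1/16}$. Therefore
\[
|\nabla_uu|\ge\frac{e^{-1/16}\sqrt n}{1+3/16}\ge\frac{\sqrt n}2 .
\]

(iv) Let $u_n$ be as in (iii). Choose $\delta_n\in(0,1)$ so small that $\delta_n\to0$ and $\delta_n\|u_n\|_{C^n}\to0$, and put
\[
\eta_n(x)=\exp_e\big((\pi-\delta_n)u_n\big)(x)=-x\cos\delta_n+u_n(x)\sin\delta_n .
\]
Then $\eta_n\to\iota$ in $C^\infty$. The points $x$ and $\eta_n(x)$ are at distance $\pi-\delta_n<\pi$, so they are joined by a unique minimizing geodesic of $\Sp$. Along the path $t\mapsto\exp_e(t(\pi-\delta_n)u_n)$ every particle follows this geodesic. This path is therefore the unique shortest one from $e$ to $\eta_n$, and by (iii) its initial vorticity is at least $\sqrt n$ in $L^\infty$.
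\end{proof}

\begin{remark}
Part (iv) shows that the failure of a priori estimates is not just an effect of non-uniqueness at the single point $\iota$. The paths in (iv) are unique, and their lengths and speeds are at most $\pi$. Yet no combination of $C^k$ norms of the endpoint controls their vorticity.
\end{remark}

\section{Examples}\label{sec:ex}

\subsection{Axisymmetric flows}
Consider the Hopf field $K'(x)=(ix_1,-ix_2)$. Its flow commutes with $J$ and preserves $\zeta=2a_1a_2$. Hence, if $f=\varphi(\zeta)$ satisfies \eqref{eq:cond}, then the diffeomorphisms $\gamma_t$ of Theorem \ref{thm:explicit} commute with the flow of $K'$. They are axisymmetric in the sense of \cite{LMP}.

These flows descend to $\mathbb S^2$ under the Hopf projection $x\mapsto(2x_1x_2,\ |x_1|^2-|x_2|^2)$. Put $h=|a_1|^2-|a_2|^2$, so that $\Sigma_f$ is described by $(|\zeta|^2+h^2)(1+|\varphi|^2)^2=1$. From \eqref{eq:Phi} we find that the particle with label $(\zeta,h)$ has position
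\[
\Big(e^{2it}\zeta+2h\bar\varphi-e^{-2it}\bar\varphi^2\bar\zeta,\ \ (1-|\varphi|^2)h-2\re\big(e^{2it}\varphi\zeta\big)\Big)\in\mathbb S^2
\]
and carries the swirl
\[
\sigma=\langle v,K'\rangle=(1+|\varphi|^2)\,h .
\]
After rescaling $\Sp$ to radius two and choosing the orientation, these formulas describe in Lagrangian form a family of time-periodic solutions of the system
\[
\partial_t\Delta\psi+\{\psi,\Delta\psi\}+\{\psi,\sigma\}=0,\qquad \partial_t\sigma+\{\psi,\sigma\}=0
\]
on $\mathbb S^2$, which was derived in \cite{LMP} and studied further by Modin and Preston \cite{MoP}. The family depends on a free holomorphic function $\varphi$ of one variable.

All the functions used in parts (ii)--(iv) of Theorem \ref{thm:fibre} are of this type. Those statements therefore hold inside the group of axisymmetric diffeomorphisms, and the exponential map of that group also has an infinite-dimensional fibre. There is no conflict with the Fredholm theorem of \cite{LMP}, which requires small swirl: here $\sigma$ takes every value in $[-1,1]$.

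\subsection{Spherical space forms}
Every closed $3$-manifold of constant curvature one is isometric to $\Sp/\Gamma$, where $\Gamma$ is a finite subgroup of $U(2)$; see \cite{Th}. For $g\in U(2)$ we have $J(ga)=\overline{\det g}\;gJa$. Hence the flow \eqref{eq:Phi} commutes with $\Gamma$ whenever
\begin{equation}\label{eq:equiv}
f(ga)\det g=f(a),\qquad g\in\Gamma .
\end{equation}
The Jacobian determinant of two algebraically independent $\Gamma$-invariant polynomials is a nonzero solution of \eqref{eq:equiv}, and so is its product with any nonzero invariant polynomial. Thus \eqref{eq:equiv} has an infinite-dimensional space of polynomial solutions. Theorem \ref{thm:explicit} now yields the following.

\begin{cor}
On every closed $3$-manifold of constant curvature one, the group $\Diff_\mu$ contains smooth families of closed geodesics through $e$ of arbitrarily large dimension. They have the common period $2\pi$, and their velocity fields are real analytic and non-steady.
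\end{cor}

\subsection{Higher dimensions}
The computation in Theorem \ref{thm:explicit} rests only on \eqref{eq:rho} and \eqref{eq:rot}, and these identities have analogues in every $\C^m$. Let $F(a)$ be a skew-symmetric $m\times m$ matrix which is holomorphic on the unit ball and small in $C^1$ on its closure, and put
\[
\Phi_t(a)=e^{it}a+e^{-it}\,\overline{F(a)a}.
\]
Skew-symmetry gives $|\Phi_t|^2=|a|^2+|F(a)a|^2$, and holomorphy gives \eqref{eq:rot}. The same proof then produces shortest paths from the identity to the antipodal map on every odd-dimensional sphere. The classification in Theorem \ref{thm:class}, on the other hand, uses the fact that $u^\perp$ is two-dimensional. We do not know whether all shortest paths on higher-dimensional spheres arise from complex varieties.

\end{document}
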